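\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\lev}{\mathfrak l}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}

\title{Normalized characters of simple Lie algebras are Lorentzian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the theorem of Huh, Matherne, M\'esz\'aros, and St.~Dizier on normalized Schur polynomials to the irreducible characters of every simple Lie algebra. We first prove a Hodge index theorem for the Knizhnik--Zamolodchikov connection and apply it to weight spaces of triple tensor products. A Bochner argument then passes from the resulting quadratic forms to polynomials of all degrees. In particular, weight multiplicities of every type satisfy an exact finite-difference form of log-concavity in every direction. The same Hodge index theorem shows that the $2\times2$ heat-bath chain on contingency tables mixes in polynomial time for all dimensions and margins.
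\end{abstract}

\section{Introduction}

Graham \cite{Graham} and Okounkov \cite{Ok1} showed that multiplicities for reductive groups are log-concave in the semiclassical limit, and Okounkov \cite{Ok2} asked what remains true before the limit is taken. His conjecture for Littlewood--Richardson coefficients is false \cite{CDW}. For weight multiplicities in type $A$, Huh, Matherne, M\'esz\'aros, and St.~Dizier \cite{HMMS} found an exact statement: normalized Schur polynomials are Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}. This has been extended to skew Schur polynomials by Zhang \cite{Zhang} and Nguyen-Dang \cite{ND}, to key and Schubert polynomials by Nguyen-Dang and Wang \cite{NDW}, and to parabolic Verma modules by Khare, Matherne, and St.~Dizier \cite{KMS}. All these characters belong to type $A$. Already for $\mathfrak{sp}_4$, a root string can have multiplicities $1,1,2,1,1$ \cite{HMMS}. Here we give a form of the Lorentzian property that holds in all types.

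Let $\g$ be a complex simple Lie algebra. All modules are finite-dimensional, and $m_V(\mu)=\dim V_\mu$. Fix a nontrivial irreducible module $E$ which is either minuscule or is the module of dimension $7$, $26$, or $248$ in type $G_2$, $F_4$, or $E_8$. Every $\g$ has such a module. Let $A$ be the set of weights of $E$, and put $w=m_E$. For a real function $x$ on $A$ and a function $m$ on the weight lattice, define
\[
 (D_xm)(\nu)=\sum_{\beta\in A}w(\beta)\,x(\beta)\,m(\nu-\beta).
\]
For a weight $\nu$ and $d\ge0$, the \emph{normalized character} of $V$ is
\[
 \cN_{d,\nu}(V)(x)=\frac1{d!}\,(D_x^{\,d}m_V)(\nu),
\]
where $x$ ranges over the affine functions on the real span of the roots. For $\g=\mathfrak{sl}_n$ and $E=(\C^n)^*$, the values $x_1,\ldots,x_n$ of $x$ on $A$ are free coordinates. If $\lambda$ is a partition of $d$, then
$\cN_{d,0}(V_\lambda)=\sum_\alpha K_{\lambda\alpha}x^\alpha/\alpha!$
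is the normalized Schur polynomial.

Let $\cK$ be the open cone of affine functions that are positive on $A$. Following Br\"and\'en and Leake \cite{BL}, a homogeneous polynomial $p$ of degree $d$ is \emph{Lorentzian on $\cK$} if it is zero or if, for all $x_1,\ldots,x_d\in\cK$, the number $\partial_{x_1}\cdots\partial_{x_d}p$ is positive and, when $d\ge2$, the Hessian of $\partial_{x_3}\cdots\partial_{x_d}p$ has exactly one positive eigenvalue. For the positive orthant this is the usual notion.

\begin{theorem}\label{thm:main}
For every irreducible $\g$-module $V$, every weight $\nu$, and every $d\ge0$, the polynomial $\cN_{d,\nu}(V)$ is Lorentzian on $\cK$.
\end{theorem}

The operator $D_1$ is a multiple of a local average. For a linear function $h$, the operator $D_h$ is a finite difference in the direction $h$. The case $d=2$ gives
\[
 (D_1^2m_V)\,(D_h^2m_V)\le(D_1D_hm_V)^2
\]
at every weight and for every $h$. This is a lattice version of the inequality $ff''\le(f')^2$, with no error term.

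Theorem~\ref{thm:main} rests on a stronger statement in degree two. Let $f$ be any real function on $A$. For $\sigma\in A+A$, let $\bar f(\sigma)$ be the average of $f(\beta)$ over the pairs $(\beta,\gamma)\in A^2$ with $\beta+\gamma=\sigma$, weighted by $w(\beta)w(\gamma)$. Put
\begin{equation}\label{eq:Q}
 Q_{m,\nu}(f)=\sum_{\beta,\gamma\in A}w(\beta)w(\gamma)\,m(\nu-\beta-\gamma)
 \Bigl[f(\beta)f(\gamma)-\tfrac14\bigl(f(\beta)+f(\gamma)-2\bar f(\beta+\gamma)\bigr)^2\Bigr].
\end{equation}

\begin{theorem}\label{thm:quad}
For every irreducible $V$ and every weight $\nu$, the quadratic form $Q_{m_V,\nu}$ has at most one positive eigenvalue.
\end{theorem}

The square in \eqref{eq:Q} vanishes when $f$ is affine. It is therefore invisible for Schur polynomials, where $A$ is a simplex. In general the constant $\frac14$ cannot be lowered (Example~\ref{ex:sp4}).

The proof in \cite{HMMS} uses Schubert varieties, and we know of no such model for weight multiplicities in other types. Our substitute is suggested by the relation between Schubert calculus and the Gaudin model \cite{MTV}. A weight space of $E\otimes E\otimes V$ carries the Knizhnik--Zamolodchikov connection with an irregular singularity at infinity \cite{FMTV}. We modify the underlying bundle at infinity and imitate the Riemann--Roch proof of the Hodge index theorem \cite{Gro}. Irreducibility of the connection takes the place of irreducibility of a surface. The outcome is in the spirit of Mochizuki's Bogomolov--Gieseker inequality for irregular connections \cite{Mo}, which we do not use.

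Section~\ref{sec:hodge} proves the Hodge index theorem. Section~\ref{sec:weights} decomposes weight spaces into irreducible pieces and deduces Theorem~\ref{thm:quad}. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and gives applications to symplectic and orthogonal multiplicities and to contingency tables.

\section{A Hodge index theorem for the Knizhnik--Zamolodchikov connection}\label{sec:hodge}

In this section $i,j,k$ denote distinct elements of $\{1,2,3\}$.

\begin{theorem}\label{thm:hodge}
Let $H$ be a finite-dimensional complex vector space with operators $t_i$ and $\Omega_{ij}=\Omega_{ji}$. Suppose that the $t_i$ commute, are diagonalizable, and have scalar sum, and that
\[
 [\Omega_{ij},t_k]=0,\qquad[\Omega_{ij},\Omega_{ik}+\Omega_{jk}]=0.
\]
Suppose also that $H$ is irreducible under these six operators. If $b_i$ has trace zero and acts by a real scalar on each eigenspace of $t_i$, then
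\[
 \tr(b_1+b_2+b_3)^2\le2\tr(b_1^2+b_2^2+b_3^2).
\]
\end{theorem}

We may assume that $t_1+t_2+t_3=0$. Write $z_{ij}=z_i-z_j$, and let $\F$ be the function field of the plane $\C^3/\C(1,1,1)$. For $\varepsilon\in\C$, the relations imply that the operators
\[
 \nabla_i=\partial_i+t_i+\varepsilon\Bigl(\frac{\Omega_{ij}}{z_{ij}}+\frac{\Omega_{ik}}{z_{ik}}\Bigr),
 \qquad\partial_i=\frac{\partial}{\partial z_i},
\]
on $H\otimes\F$ commute.

\begin{lemma}\label{lem:irr}
If $\varepsilon\ne0$ is sufficiently small, then no proper nonzero $\F$-subspace of $H\otimes\F$ is preserved by all $\nabla_i$.
\end{lemma}

\begin{proof}
Suppose that a subspace of dimension $s>0$ is preserved. Its top exterior power is spanned by a polynomial $p$ with values in $\bigwedge^sH$ and coprime entries. Let all operators act on $\bigwedge^sH$ as derivations. Then $\nabla_1p$ is an $\F$-multiple of $p$. Write $p=p_0z_1^N+p_1z_1^{N-1}+\cdots$ over $\C(z_2,z_3)$, with $p_0\ne0$. Coprimality and comparison of degrees give
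\[
 \nabla_1p=\bigl(c+\varepsilon c_2/z_{12}+\varepsilon c_3/z_{13}\bigr)p
\]
with $c,c_2,c_3$ independent of $z_1$. The residue at $z_1=z_j$ shows that $c_j$ is an eigenvalue of $\Omega_{1j}$, and the coefficient of $z_1^N$ gives $t_1p_0=cp_0$. Let $\pi$ be the spectral projection of $t_1$ for $c$. Applying $\pi$ to the coefficient of $z_1^{N-1}$ gives
\[
 \pi(\Omega_{12}+\Omega_{13})\pi\,p_0=(c_2+c_3-N/\varepsilon)\,p_0.
\]
Thus $N/\varepsilon$ lies in a finite set that does not depend on $\varepsilon$, which forces $N=0$ for small $\varepsilon$. By symmetry, $p$ is constant. The subspace is therefore $H'\otimes\F$ with $H'\subseteq H$. Since $1,z_{ij}^{-1},z_{ik}^{-1}$ are linearly independent, $H'$ is preserved by the $t_i$ and $\Omega_{ij}$. Hence $H'=H$.
\end{proof}

Fix such an $\varepsilon$. Complete the plane to $\mathbb P^2$, and let $Y$ be the blowup of the points at infinity of the three lines $z_j=z_k$. Let $C_i$ be the exceptional curve belonging to $z_j=z_k$, and let $C_0$ be the proper transform of the line at infinity. The curves $C_1,C_2,C_3$ are disjoint, and
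\[
 C_0^2=-2,\qquad C_i^2=-1,\qquad C_0\cdot C_i=1.
\]
The function $z_{ij}$ defines a morphism $Y\to\mathbb P^1$. Its fiber over $\infty$ is $C_0+C_i+C_j$, and it maps $C_k$ isomorphically onto $\mathbb P^1$. Write $H_{i,c}$ for the eigenspaces of $t_i$, and $H_{0,c}$, with $c=(c_1,c_2,c_3)$, for the joint eigenspaces.

\begin{lemma}\label{lem:split}
For $0\le l\le3$, the completion of $H\otimes\cO_Y$ along $C_l$ is a direct sum of locally free sheaves $\cH_{l,c}$ that restrict to $H_{l,c}\otimes\cO_{C_l}$. At the generic point of $C_l$, each summand is preserved by $\nabla_1,\nabla_2,\nabla_3$. After completion at the point $C_0\cap C_i$, the summand $\cH_{i,c'}$ is the sum of the $\cH_{0,c}$ with $c_i=c'$.
\end{lemma}

\begin{proof}
Translations act on $Y$ and preserve each $C_l$. Let $C$ be $C_0$ or $C_i$, with ideal sheaf $I$. The flow of $\partial_i$ fixes $C$ pointwise. Being an algebraic action of the additive group, it also acts trivially on $I/I^2$. Thus $\partial_iI^s\subseteq I^{s+1}$ for $s\ge0$. The functions $z_{ij}^{-1}$ and $z_{ik}^{-1}$ are regular along $C$ and vanish there. Hence $\nabla_i$ acts on $H\otimes\cO_Y/I^s$ and induces $t_i$ on the graded pieces of the $I$-adic filtration.

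This sheaf is therefore the direct sum of the generalized eigenspaces of $\nabla_i$. They are $\cO_Y$-submodules by the Leibniz rule, because $\partial_i$ is nilpotent on $\cO_Y/I^s$. Pass to the limit in $s$, using $\nabla_i$ on $C_i$ and all three operators on $C_0$. The second assertion holds because the three operators commute and are regular at the generic point of $C_l$. For the third, both sides reduce to the same generalized eigenspace of $\nabla_i$ modulo every power of the maximal ideal.
\end{proof}

Let $a=(a_l(c))$ be a family of integers, one for each summand $\cH_{l,c}$. We also regard $a_l$ as the operator that acts on $H_{l,c}$ by $a_l(c)$. Let $\cE_a$ be the sheaf of $H$-valued rational functions that are regular on the plane and whose component in $\cH_{l,c}$ has pole order at most $a_l(c)$ along $C_l$. Put
\[
 q(a)=\tr\bigl(-2a_0^2+2a_0(a_1+a_2+a_3)-a_1^2-a_2^2-a_3^2\bigr).
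\]

\begin{lemma}\label{lem:chi}
The sheaf $\cE_a$ is locally free with determinant $\cO_Y(\sum_l\tr(a_l)C_l)$. The function $\chi(\cE_a)-q(a)/2$ is affine in $a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, each boundary point has a formal frame adapted to the decompositions along all boundary curves through it. In this frame the completed stalk of $\cE_a$ is a direct sum of principal fractional ideals, generated by monomials in the equations of these curves. This proves the first assertion. It also shows that lowering $a_l(c)$ by one gives a subsheaf whose quotient is a vector bundle on $C_l\cong\mathbb P^1$.

That bundle is obtained from $H_{l,c}\otimes\cO_Y(a_l(c)C_l)|_{C_l}$ by allowing the prescribed poles at the crossing points. For $l=0$ and $l=i$, respectively, its degree is
\[
 \dim H_{0,c}\cdot\Bigl(-2a_0(c)+\sum_ia_i(c_i)\Bigr)
 \qquad\text{and}\qquad
 \tr\bigl((a_0-a_i)|_{H_{i,c}}\bigr).
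\]
In both cases this is $\frac12\,\partial q/\partial a_l(c)$. The Euler characteristic of a bundle on $\mathbb P^1$ is its degree plus its rank, so all first differences of $\chi(\cE_a)-q(a)/2$ are constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Let $r=\dim H$ and $N=2r+1$. Let $\ell=C_0+C_1+C_2+C_3$, the pullback of the line at infinity. Suppose that $\tr a_l=0$ for all $l$, and put $\cE=\cE_{na}$ for an integer $n\ge1$. Then $\det\cE$ is trivial.

The operator $\Theta_i=z_{ij}z_{ik}\nabla_i$ preserves regularity on the plane. By Lemma~\ref{lem:split}, it maps $\cE(s\ell)$ into $\cE((s+2)\ell)$ for every $s$. The shift by $2$ does not depend on $n$. Suppose that $\cE(-N\ell)$ has a nonzero global section $v$. By Lemma~\ref{lem:irr}, the images of $v$ under words of length less than $r$ in the $\Theta_i$ span $H\otimes\F$. They are sections of $\cE(-\ell)$. The wedge of $r$ independent ones is a nonzero section of $\cO_Y(-r\ell)$, which is impossible. Hence $H^0(\cE(-N\ell))=0$.

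The dual connection is also irreducible and satisfies the same pole bound on $\cE^\vee$. Thus $H^0(\cE^\vee(-N\ell))=0$. Since $-K_Y=3C_0+2(C_1+C_2+C_3)$ is effective, Serre duality gives $H^2(\cE(N\ell))=0$. For a general line $\Lambda\sim\ell$, the restriction sequences now give
\[
 \chi(\cE(N\ell))\le h^0(\cE(N\ell))\le\sum_{s=1-N}^{N}h^0\bigl(\cE(s\ell)|_\Lambda\bigr).
\]
The right side is $O(n)$, because $\cE\subseteq H\otimes\cO_Y(cn\ell)$ for a constant $c$, with equality on the plane. The left side is $n^2q(a)/2+O(n)$ by Lemma~\ref{lem:chi}. Therefore $q(a)\le0$.

By homogeneity and continuity, $q(a)\le0$ for all real $a$ with $\tr a_l=0$ for all $l$. The theorem is the case $a_i=b_i$ and $a_0=(b_1+b_2+b_3)/2$.
\end{proof}

\section{Weight spaces and the quadratic form}\label{sec:weights}

Let $(\ ,\ )$ be the Killing form. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$ and Hermitian inner products on modules such that $e_\alpha^*=e_{-\alpha}$ and weight spaces are orthogonal. We use two facts from the theory of $\mathfrak{sl}_2$. The operator $e_\alpha$ is injective on $V_\mu$ if $(\mu,\alpha)<0$, and it is nonzero on $V_\mu$ if $\mu$ and $\mu+\alpha$ are both weights of $V$.

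Let $\theta$ be the highest weight of $E$. The nonzero weights of $E$ form one Weyl orbit, so they have equal length and multiplicity one. If $E$ is not minuscule, they are the short roots, and they are weights of every nontrivial module. In that case they form an irreducible root system $\Psi$ of full rank, of type $A_2$, $D_4$, or $E_8$. Recall that the roots of an irreducible system that are not orthogonal to a given nonzero vector span the whole space.

We begin with two factors. Let $M$ be a nontrivial irreducible module. Call a subspace of
$(E\otimes M)_\kappa=\bigoplus_\beta E_\beta\otimes M_{\kappa-\beta}$
\emph{stable} if it is graded by $\beta$ and preserved by all $X_\alpha=e_{-\alpha}\otimes e_\alpha$. A minimal nonzero stable subspace is \emph{simple}. Orthogonal complements of stable subspaces are stable. Isomorphisms are required to preserve the grading and to commute with the $X_\alpha$.

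\begin{proposition}\label{prop:two}
If $\kappa\ne0$ or $E$ is minuscule, then $(E\otimes M)_\kappa$ is a direct sum of isomorphic simple subspaces. Otherwise it is the direct sum of a simple subspace and a stable subspace of $E_0\otimes M_0$.
\end{proposition}

\begin{proof}
We may assume that the space is nonzero and that $\kappa$ is dominant. Say that $\beta$ \emph{occurs} if $E_\beta\otimes M_{\kappa-\beta}\ne0$. Let $\lambda$ be the highest weight of $M$, and let $I$ be the set of simple roots appearing in $\theta+\lambda-\kappa$. Let $J$ be the union of the connected components of $I$ that are not orthogonal to $\theta$, and let $\lev$ be the Levi subalgebra of $J$.

If $\beta$ occurs, then $\theta-\beta\in\Z I$. Hence $\beta$ is a weight of the $\lev$-module $E'$ generated by $E_\theta$, and the $X_\alpha$ with $\alpha\notin\Z J$ act by zero. The sum of the $M_\mu$ with $\mu\in\lambda+\Z I$ is irreducible for the Levi subalgebra of $I$. Since $J$ is a union of components of $I$, the sum over $\mu\in\kappa-\theta+\Z J$ is a multiple of one irreducible $\lev$-module $M'$. It therefore suffices to study $H'=(E'\otimes M')_\kappa$. If $0$ is a weight of $E'$, then $\lev=\g$ and $M'=M$.

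\smallskip\noindent
\emph{Step 1. There is a simple $U\subseteq H'$ such that the weights $\beta\ne0$ with $U_\beta\ne0$ form a nonempty set orthogonal to no root of $\lev$.}

If $(\beta,\alpha)<0\le(\kappa,\alpha)$, then $X_{-\alpha}$ injects the summand of $\beta$ into that of $\beta+\alpha$. We construct a path of such steps and take a simple subspace that meets its first summand.

Suppose first that $0$ does not occur. The weight $\beta_0=\theta-\sum_{\alpha\in J}\alpha$ lies in $A$, as one sees by subtracting these roots one at a time. Moreover $\kappa-\beta_0\le\lambda$ in the root order. Choose a minimal $\beta\in A$ with $\beta\le\beta_0$ and $\mu:=\kappa-\beta\le\lambda$. If $(\mu,\alpha)<0$ for a simple root $\alpha$, then $\mu+\alpha\le\lambda$ and $(\beta,\alpha)>0$, so $\beta-\alpha$ contradicts minimality. Thus $\mu$ is dominant, and $\beta$ occurs. Now repeatedly add to $\beta$ a simple root that pairs negatively with it. The path ends at a dominant weight that occurs, hence at $\theta$, and it uses every root in $J$.

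Suppose next that $0$ occurs. Choose a simple root $\beta$ of $\Psi$, with $(\kappa,\beta)>0$ if $\kappa\ne0$. Then $\beta$ occurs. Add the other simple roots of $\Psi$ one at a time, each adjacent to an earlier one. The weights on this path are nonzero and span the whole space.

\smallskip\noindent
\emph{Step 2. The subspace $U$ contains every summand of $H'$ with $\beta\ne0$.}

In this step $\beta$ and $\beta'$ are nonzero weights of $E'$. The orthogonal projection onto $U$ induces a projection $S_\beta$ of $M'_{\kappa-\beta}$. Call an element $u$ of weight $\beta-\beta'$ in the enveloping algebra of $\lev$ \emph{good} for $(\beta,\beta')$ if $uS_\beta=S_{\beta'}u$. Composites and adjoints of good elements are good. We first check that the following elements, which we call \emph{links}, are good:
\[
 e_{\beta-\beta'}\ \text{ if $\beta-\beta'$ is a root},\qquad
 e_{-\beta'}e_\beta\ \text{ if $0$ is a weight of $E'$}.
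\]
The first comes from $X_{\beta-\beta'}$. The second comes from $X_{-\beta'}X_\beta$, provided that $e_{\beta'}e_{-\beta}$ is nonzero on $E_\beta$. If $(\beta,\beta')>0$, this product acts on $E_\beta$ as $[e_{\beta'},e_{-\beta}]$, so it is nonzero. The case $(\beta,\beta')<0$ follows, because $e_{\beta'}$ and $e_{-\beta'}$ have the same kernel in $E_0$. If $(\beta,\beta')=0$, choose $\delta\in\Psi$ with $(\delta,\beta)>0$ and $(\delta,\beta')\ne0$. Then $\beta-\delta\in\Psi$ is also not orthogonal to $\beta'$. Hence $e_{-\beta'}e_\delta e_{\beta-\delta}$ and $e_{-\beta'}e_{\beta-\delta}e_\delta$ are good, and their difference is a nonzero multiple of $e_{-\beta'}e_\beta$.

We prove by induction on $k$ that every product $u$ of $k$ root vectors of $\lev$, with total weight $\beta-\beta'$, is good. This is clear for $k=0$. Cartan elements act on weight spaces by scalars, so by induction we may reorder the factors. Call $u$ \emph{trapped} if $\beta=\beta'$ and all its roots are orthogonal to $\beta$.

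Suppose that $u$ is not trapped. Since $\beta$ and $\beta'$ have equal length, $u$ has factors $e_\alpha$ and $e_{\alpha'}$ with $(\beta,\alpha)>0$ and $(\beta',\alpha')<0$. If $\alpha\ne\beta$, then $e_\alpha$ is a link for $(\beta,\beta-\alpha)$. We move it to the right end and apply induction. If $\alpha'\ne-\beta'$, we do the same at the left end. If neither is possible for any choice of factors, then $e_\beta$ and $e_{-\beta'}$ appear as two separate factors. (When $\beta'=-\beta$, the total weight $2\beta$ forces two copies of $e_\beta$.) We then split off the link $e_{-\beta'}e_\beta$. So untrapped products of length $k$ are good.

The same argument gives the following when $0$ is a weight of $E'$:
\begin{equation}\label{eq:extra}
 e_{-\beta'}u'\text{ is good for every product $u'$ of weight $\beta$ and length at most $k$.}
\end{equation}
Indeed, if $u'$ has length less than $k$, then $e_{-\beta'}u'$ is untrapped. In length $k$ we may therefore reorder $u'$. It has a factor $e_\alpha$ with $(\beta,\alpha)>0$. Move this factor to the right end of $u'$ if $\alpha\ne\beta$, and to the left end of $u'$ if $\alpha=\beta$. In either case a link splits off and the rest is good.

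Now let $u$ have weight zero and length $k$, and let $v$ be a link for $(\beta,\beta')$. We claim that $[v,u]$ is good. For a link of the first kind, $[v,u]$ is a combination of untrapped products of length at most $k$. For the second kind, use \eqref{eq:extra} and its adjoint. It follows that
\[
 v\,[S_\beta,u]=[S_{\beta'},u]\,v.
\]
Thus links carry the kernels of the operators $[S_\beta,u]$ on $U_\beta$ into one another. Together with their images in the summand of $0$, these kernels form a stable subspace of $U$. By Step 1, $u$ is untrapped at some $\beta$ with $U_\beta\ne0$, so this subspace is nonzero and equals $U$. Hence $u$ preserves every $U_\beta$. The same holds for $u^*$, so $u$ commutes with every $S_\beta$. This completes the induction. Step 2 follows from the irreducibility of $M'$.

\smallskip\noindent
\emph{Step 3.} The orthogonal complement of $U$ in $H'$ lies in $E_0\otimes M_\kappa$, so it is killed by all $X_\alpha$. It remains to show that it is zero when $\kappa\ne0$. If $\gamma\in\Psi$ and $(\kappa,\gamma)<0$, then $e_\gamma$ is injective on $M_\kappa$. The complement is therefore killed by $e_{-\gamma}\otimes1$, and hence by $e_\gamma\otimes1$. Every root of $\Psi$ orthogonal to $\kappa$ is a difference of two that are not, and long root vectors kill $E_0$. So the complement is killed by $\g\otimes1$ and must vanish.
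\end{proof}

Let $V$ be a nontrivial irreducible module and put $H=(E\otimes E\otimes V)_\nu$. Choose a real Cartan element $t$ that separates the weights of $E$ and those of $V$. Let $t_i$ be its action on the $i$th factor. Let $\Omega_{ij}$ be the action on the factors $i$ and $j$ of the Casimir tensor $\sum_ah_a\otimes h_a+\sum_\alpha X_\alpha$, where the $h_a$ form an orthonormal basis of the real Cartan subalgebra. These operators are self-adjoint and satisfy the relations of Theorem~\ref{thm:hodge}. Thus $H$ is a direct sum of irreducible subspaces.

Fix one of them, $U$. A \emph{state} is a triple $(\beta,\gamma,\mu)$ with sum $\nu$ and $E_\beta\otimes E_\gamma\otimes V_\mu\ne0$. The space $U$ is graded by states. Put
\[
 \rho(\beta,\gamma,\mu)=\frac{\dim\bigl(U\cap(E_\beta\otimes E_\gamma\otimes V_\mu)\bigr)}{\dim(E_\beta\otimes E_\gamma\otimes V_\mu)}.
\]

\begin{lemma}\label{lem:const}
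The function $\rho$ is constant on the states other than $(0,0,0)$.
\end{lemma}

\begin{proof}
A \emph{line} is the set of states with one coordinate prescribed. The part of $U$ over a line is a stable subspace of a sum of copies of a space $(E\otimes M)_\kappa$, with $M=E$ or $M=V$. By Proposition~\ref{prop:two}, $\rho$ is constant on the line, except possibly at a state whose two free coordinates vanish.

Suppose that $\nu\ne0$ or $E$ is minuscule. An exceptional state can arise only for nonminuscule $E$, and it is $(0,0,\nu)$ up to the order of the coordinates. Choose $\beta\in\Psi$ with $\beta\ne\nu$ and $(\nu,\beta)>0$. Consecutive states in the sequence
\[
 (0,0,\nu),\qquad(\beta,0,\nu-\beta),\qquad(\beta,-\beta,\nu)
\]
lie on lines whose free coordinates have nonzero sum. Hence $\rho$ is constant on every line, and in particular depends only on $\gamma$.

The weights of $E\otimes V$ are those of its highest irreducible component $M$. Thus the possible values of $\gamma$ are the weights that occur in $(E\otimes M)_\nu$. By Proposition~\ref{prop:two}, one simple subspace meets all their summands, so any two of them are joined by steps $\gamma\to\gamma-\alpha$ through such values. For each step, $e_\alpha$ is nonzero on $(E\otimes V)_{\nu-\gamma}$. Hence there is a state $(\beta,\gamma,\mu)$ for which $(\beta+\alpha,\gamma-\alpha,\mu)$ or $(\beta,\gamma-\alpha,\mu+\alpha)$ is also a state. The two states share a line, so $\rho$ is constant.

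If $\nu=0$ and $E$ is not minuscule, the only exceptional state is $(0,0,0)$. The last argument applies to the values $\gamma\in\Psi$, which are joined by steps within $\Psi$. Finally, $(\beta,0,-\beta)$ shares a line with $(0,\beta,-\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Write $Q=Q_{m_V,\nu}$ and $H=(E\otimes E\otimes V)_\nu$. Let $b_1,b_2,b_3$ act on the summand of $(\beta,\gamma,\mu)$ by $f(\beta)$, $f(\gamma)$, and $2\bar f(\beta+\gamma)$. Then $\tr b_3=2\tr b_1=2\tr b_2$ and $\tr(b_1+b_2)b_3=\tr b_3^2$. Expanding \eqref{eq:Q} gives
\begin{equation}\label{eq:trace}
 4Q(f)=\tr b_3^2-\tr(b_1-b_2)^2=\tr(b_1+b_2+b_3)^2-2\tr(b_1^2+b_2^2+b_3^2).
\end{equation}
If $V$ is trivial, then $b_3$ is a scalar, and the first expression proves the theorem. Assume that $V$ is nontrivial.

Suppose that $(0,0,0)$ is not a state, and let $\tr b_1=0$. By Lemma~\ref{lem:const}, each $b_i$ has trace zero on each irreducible summand of $H$. Applying Theorem~\ref{thm:hodge} to the summands and adding gives $Q(f)\le0$. Thus $Q$ is nonpositive on a subspace of codimension at most one.

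In the remaining case, $\nu=0$ and $E$ is not minuscule. The form $Q$ is invariant under the Weyl group. The invariant functions form a plane, which is $Q$-orthogonal to the complementary space of functions with $f(0)=0$ and $\sum_{\beta\in\Psi}f(\beta)=0$. For such an $f$, the $b_i$ have trace zero and vanish at the state $(0,0,0)$. So $Q(f)\le0$ as before. It suffices to show that $Q(f_0)\le0$, where $f_0$ is the indicator function of $0$.

Put $r=w(0)$ and $N=|\Psi|$, and let $s$ be the number of ordered pairs in $\Psi$ with sum $\theta$. By \eqref{eq:Q},
\[
 Q(f_0)=\frac{r^4}{r^2+N}\,m_V(0)-\frac{Nrs}{2(2r+s)}\,m_V(\theta).
\]
In types $G_2,F_4,E_8$, the triple $(r,N,s)$ is $(1,6,2)$, $(2,24,8)$, $(8,240,56)$. The two coefficients are then $(\frac17,\frac32)$, $(\frac47,16)$, $(\frac{256}{19},\frac{2240}3)$. The simple root vectors embed $V_0$ in the direct sum of the weight spaces of the simple roots, and each of these has dimension at most $m_V(\theta)$. Hence $m_V(0)\le8\,m_V(\theta)$, which gives $Q(f_0)\le0$ in all three cases.
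\end{proof}

\begin{example}\label{ex:sp4}
Let $\g=\mathfrak{sp}_4$ and $E=\C^4$, with weights $\pm\epsilon_1,\pm\epsilon_2$. Let $V$ have highest weight $2\epsilon_1+2\epsilon_2$. This is the module with the root string $1,1,2,1,1$. Take $\nu=2\epsilon_2$, and put $b=f(\epsilon_2)$ and $s_i=f(\epsilon_i)+f(-\epsilon_i)$. Then
\[
 Q_{m_V,\nu}(f)=s_1^2+2b(s_1+s_2)-\tfrac14(s_1-s_2)^2
 =(s_1+s_2)\bigl(2b+\tfrac34s_1-\tfrac14s_2\bigr).
\]
With any smaller constant in place of $\frac14$ in \eqref{eq:Q}, the form would have two positive eigenvalues.
\end{example}

\section{Difference operators and the main theorem}\label{sec:main}

We adapt the Bochner method of Shenfeld and van Handel \cite{SvH}; see also \cite{BL}. For $m\ge0$, let $R_{m,\nu}$ be the form \eqref{eq:Q} with $\frac12$ in place of $\frac14$. Then $R_{m,\nu}\le Q_{m,\nu}$, and the associated bilinear form is
\begin{equation}\label{eq:R}
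 R_{m,\nu}(f,g)=\sum_{\beta,\gamma}w(\beta)w(\gamma)\,m(\nu-\beta-\gamma)
 \bigl[2\bar f(\beta+\gamma)\bar g(\beta+\gamma)-f(\beta)g(\beta)\bigr].
\end{equation}
If $x$ is affine, then $2\bar x(\beta+\gamma)=x(\beta)+x(\gamma)$, so
\begin{equation}\label{eq:affine}
 R_{m,\nu}(f,x)=(D_fD_xm)(\nu).
\end{equation}
For $\beta\in A$, define $f^\beta(\gamma)=2\bar f(\beta+\gamma)-f(\beta)$. Thus $x^\beta=x$ for affine $x$.

\begin{lemma}\label{lem:local}
Let $m\ge0$ and $x\in\cK$. For all functions $f,g$ on $A$,
\begin{align}
 R_{D_xm,\nu}(f,g)&=\sum_\beta w(\beta)g(\beta)\,R_{m,\nu-\beta}(f^\beta,x),\label{eq:loc1}\\
 R_{D_xm,\nu}(f,f)&\le\sum_\beta w(\beta)x(\beta)\,R_{m,\nu-\beta}(f^\beta,f^\beta).\label{eq:loc2}
\end{align}
\end{lemma}

\begin{proof}
Both sides are linear in $m$, so we may take $m$ to be supported at one point $\nu-\tau$, with $\tau\in A+A+A$. Choose a random triple $(\beta_1,\beta_2,\beta_3)\in A^3$ with sum $\tau$, with probability proportional to $w(\beta_1)w(\beta_2)w(\beta_3)$. Scale $m$ so that the sums become expectations. On functions of one coordinate, put
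\[
 \langle f,g\rangle=\mathbb E[f(\beta_1)g(\beta_1)],\qquad
 (Kf)(\beta_3)=\mathbb E[f(\beta_1)\mid\beta_3]=\bar f(\beta_1+\beta_2).
\]
The operator $K$ is self-adjoint and $K1=1$. The sum $X=x(\beta_1)+x(\beta_2)+x(\beta_3)$ is a positive constant, so $Kx=(X-x)/2$.

Expanding $\mathbb E(f(\beta_1)+f(\beta_2)+f(\beta_3))^2\ge0$ gives $K\ge-\frac12$. By \eqref{eq:trace}, $Q_{m_E,\tau}(f)$ is a positive multiple of $\langle f,(2K-1)(K+1)f\rangle$. Theorem~\ref{thm:quad} for $V=E$ therefore gives $K\le\frac12$ on functions of mean zero. Hence $T=1-4K^2$ is positive semidefinite on these functions.

By \eqref{eq:R}, the left side of \eqref{eq:loc1} is $2\langle x,Kf\cdot Kg\rangle-\langle Kx,fg\rangle$. Put
\[
 F=f^{\beta_3}(\beta_1)=2(Kf)(\beta_2)-f(\beta_3).
\]
By \eqref{eq:affine}, the right side is $\mathbb E[g(\beta_3)\,F\,x(\beta_2)]$, which is the same number.

Since $\mathbb E[F\mid\beta_3]=(2K^2f-f)(\beta_3)$, the right side of \eqref{eq:loc2} is
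\[
 2\langle x,(2K^2f-f)^2\rangle-\mathbb E[x(\beta_3)F^2]
 =\langle x,\,8(K^2f)^2-4f\cdot K^2f+f^2\rangle-4\langle Kx,(Kf)^2\rangle.
\]
Subtract the left side and substitute $Kx=(X-x)/2$. The result is
\[
 \tfrac12\langle x,(Tf)^2\rangle+\tfrac X2\langle f,Tf\rangle.
\]
We have $T1=-3$, $Tx=-X$, and $\langle x,1\rangle=X/3$. It follows that this expression is unchanged when a constant is added to $f$. For $f$ of mean zero, both terms are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x_1,\ldots,x_d\in\cK$. The number $(D_{x_1}\cdots D_{x_d}m_V)(\nu)$ is positive if $\nu$ is a weight of $E^{\otimes d}\otimes V$. Otherwise the polynomial is zero. By \eqref{eq:affine}, it remains to show that $R_{m,\nu}$ has at most one positive eigenvalue for all $\nu$ whenever $m=D_{x_1}\cdots D_{x_k}m_V$ with $x_1,\ldots,x_k\in\cK$. For $k=0$ this follows from Theorem~\ref{thm:quad}. Assume it for $m$, let $x\in\cK$, and put $B=R_{D_xm,\nu}$.

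Write $1_\beta$ for the indicator function of $\beta$, and put
\[
 p(\beta)=B(x,1_\beta)=w(\beta)R_{m,\nu-\beta}(x,x)\ge0.
\]
If $p(\beta)=0$, then $R_{m,\nu-\beta}=0$, and $1_\beta$ lies in the kernel of $B$ by \eqref{eq:loc1}. We may therefore work on $A_+=\{\beta:p(\beta)>0\}$. For $\beta\in A_+$, the induction hypothesis gives
\[
 R_{m,\nu-\beta}(f^\beta,f^\beta)\,R_{m,\nu-\beta}(x,x)\le R_{m,\nu-\beta}(f^\beta,x)^2.
\]
Together with Lemma~\ref{lem:local}, this yields
\begin{equation}\label{eq:bochner}
 B(f,f)\le\sum_{\beta\in A_+}\frac{x(\beta)}{p(\beta)}\,B(f,1_\beta)^2.
\end{equation}
The operator $(Lf)(\beta)=x(\beta)B(f,1_\beta)/p(\beta)$ represents $B$ for the inner product with weights $p(\beta)/x(\beta)$. Inequality \eqref{eq:bochner} says that $L\le L^2$, so $L$ has no eigenvalue in $(0,1)$. Moreover $Lx=x$, and the off-diagonal entries of $L$ are nonnegative by \eqref{eq:R}. If $L$ is an irreducible matrix, the Perron--Frobenius theorem shows that $1$ is its largest eigenvalue and is simple. This completes the induction.

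To prove irreducibility, note that $A_+$ and the positions of the nonzero off-diagonal entries depend only on the support of $D_xm$. This support is the set of weights of $E^{\otimes(k+1)}\otimes V$, and hence of its highest irreducible component $V'$. Suppose that $A_+$ splits into two nonempty parts with no entries between them. Their indicator functions $g_1,g_2$ are then orthogonal for $R'=R_{m_{V'},\nu}$, and $R'(g_i,g_i)=R'(g_i,1)>0$ by \eqref{eq:affine}. This contradicts Theorem~\ref{thm:quad} for $V'$.
\end{proof}

We finish with two applications. The first is a three-term inequality. In the symplectic case it says that the reciprocals of the multiplicities are convex along long roots. We do not know whether the multiplicities themselves are log-concave along long roots.

\begin{corollary}
Let $\g$ be $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n}$, and let $\pm\epsilon_i$ be the weights of $\C^{2n}$. For every irreducible $V$ and every weight $\nu$, the multiplicities $m_0=m_V(\nu)$ and $m_\pm=m_V(\nu\pm2\epsilon_i)$ satisfy
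\[
 m_0\,(m_++m_-)\ge2\,m_+m_-.
\]
\end{corollary}

\begin{proof}
Take $E=\C^{2n}$. Let $f$ take the values $a,b$ at $\epsilon_i,-\epsilon_i$ and vanish elsewhere. The square in \eqref{eq:Q} contributes only when $\beta+\gamma=0$, and
\[
 Q_{m_V,\nu}(f)=m_-a^2+2m_0ab+m_+b^2-\tfrac{n-1}{2n}\,m_0(a+b)^2.
\]
By Theorem~\ref{thm:quad}, this form is not positive definite. Neither is the smaller form with matrix
\[
 \begin{pmatrix}m_--m_0/2&m_0/2\\ m_0/2&m_+-m_0/2\end{pmatrix}.
\]
Its value at $(1,1)$ is nonnegative, so its determinant $m_+m_--m_0(m_++m_-)/2$ is nonpositive.
\end{proof}

Now consider the nonnegative integer $p\times q$ matrices with prescribed row and column sums, where $p,q\ge2$. The heat-bath chain of Dyer and Greenhill \cite{DG} picks two rows and two columns uniformly at random. It then replaces the $2\times2$ submatrix by a uniformly random one with the same margins. Rapid mixing was proved for two rows in \cite{DG} and for any fixed number of rows in \cite{CDGJM}. The reduction to three rows below goes back to Caputo \cite{Caputo}. Fu, Qin, and Wang \cite{FQW} used a three-row inequality in the same way for matrices with entries $0$ and $1$.

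\begin{corollary}
For all $p,q\ge2$ and all margins, the heat-bath chain has spectral gap at least $\binom p2^{-1}\binom q2^{-1}$. If the entries have sum $N$, it comes within total variation distance $\eta$ of the uniform distribution in $O\bigl(p^2q^2(pq\log(N+1)+\log\eta^{-1})\bigr)$ steps.
\end{corollary}

\begin{proof}
Let $P_{ij}$ be conditional expectation given all rows other than $i$ and $j$, and put $L=\sum_{i<j}(1-P_{ij})$. Any two tables are connected by moves that add $\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ or its negative to a submatrix. Hence the kernel of $L$ consists of the constants.

Suppose that $p=3$, with row sums $r_1,r_2,r_3$. The tables index the monomial basis of a weight space $H$ of the $\mathfrak{sl}_q$-module $\bigotimes_i\operatorname{Sym}^{r_i}\C^q$. Define $t_i$ and $\Omega_{ij}$ as in Section~\ref{sec:weights}. The $t_i$ separate the basis vectors, and the $\Omega_{ij}$ perform all the above moves with nonzero coefficients. So $H$ is irreducible. For $g$ of mean zero, $b_k=P_{ij}g$ is a function of the remaining row $k$. Theorem~\ref{thm:hodge} gives
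\[
 \sum_k\|b_k\|^2=\langle g,b_1+b_2+b_3\rangle\le\|g\|\Bigl(2\sum_k\|b_k\|^2\Bigr)^{1/2}.
\]
Thus $P_{12}+P_{13}+P_{23}\le2$ on functions of mean zero, and $L^2\ge L$.

For general $p$, let $L_S$ be the part of $L$ belonging to a set $S$ of three rows. Then $L^2-L$ is the sum of the operators $L_S^2-L_S$ and of products of commuting projections, which come from disjoint pairs of rows. Hence $L^2\ge L$, and $L\ge1$ on functions of mean zero.

Let $P_{ij,kl}$ be the projection that resamples the submatrix in rows $i,j$ and columns $k,l$. Applying the bound just proved to the transposes of two-row tables gives $\sum_{k<l}(1-P_{ij,kl})\ge1-P_{ij}$. Summing over $i<j$ proves the bound on the gap. The mixing time follows because the transition operator is positive semidefinite and there are at most $(N+1)^{pq}$ tables.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BH} P. Br\"and\'en and J. Huh, Lorentzian polynomials, \emph{Ann. of Math.} 192 (2020).
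\bibitem{BL} P. Br\"and\'en and J. Leake, Lorentzian polynomials on cones, arXiv:2304.13203.
\bibitem{Caputo} P. Caputo, On the spectral gap of the Kac walk and other binary collision processes, \emph{ALEA} 4 (2008).
\bibitem{CDW} C. Chindris, H. Derksen, and J. Weyman, Counterexamples to Okounkov's log-concavity conjecture, \emph{Compos. Math.} 143 (2007).
\bibitem{CDGJM} M. Cryan, M. Dyer, L. A. Goldberg, M. Jerrum, and R. Martin, Rapidly mixing Markov chains for sampling contingency tables with a constant number of rows, \emph{SIAM J. Comput.} 36 (2006).
\bibitem{DG} M. Dyer and C. Greenhill, Polynomial-time counting and sampling of two-rowed contingency tables, \emph{Theoret. Comput. Sci.} 246 (2000).
\bibitem{FMTV} G. Felder, Y. Markov, V. Tarasov, and A. Varchenko, Differential equations compatible with KZ equations, \emph{Math. Phys. Anal. Geom.} 3 (2000).
\bibitem{FQW} W. Fu, Q. Qin, and G. Wang, Spectral gap for the binary fixed-margin swap chain, preprint, 2026.
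\bibitem{Graham} W. Graham, Logarithmic convexity of push-forward measures, \emph{Invent. Math.} 123 (1996).
\bibitem{Gro} A. Grothendieck, Sur une note de Mattuck--Tate, \emph{J. Reine Angew. Math.} 200 (1958).
\bibitem{HMMS} J. Huh, J. P. Matherne, K. M\'esz\'aros, and A. St.~Dizier, Logarithmic concavity of Schur and related polynomials, \emph{Trans. Amer. Math. Soc.} 375 (2022).
\bibitem{KMS} A. Khare, J. P. Matherne, and A. St.~Dizier, Log-concavity of characters of parabolic Verma modules, and of restricted Kostant partition functions, arXiv:2504.01623.
\bibitem{Mo} T. Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules, \emph{Ast\'erisque} 340 (2011).
\bibitem{MTV} E. Mukhin, V. Tarasov, and A. Varchenko, Schubert calculus and representations of the general linear group, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem{ND} K.-H. Nguyen-Dang, Richardson volume models for skew Schur and skew Schur $P/Q$-functions, with an appendix by Z. Wang, arXiv:2608.10516.
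\bibitem{NDW} K.-H. Nguyen-Dang and Z. Wang, Chern flow and Chern moment algebras, arXiv:2609.02850.
\bibitem{Ok1} A. Okounkov, Brunn--Minkowski inequality for multiplicities, \emph{Invent. Math.} 125 (1996).
\bibitem{Ok2} A. Okounkov, Why would multiplicities be log-concave?, in \emph{The Orbit Method in Geometry and Physics}, Progr. Math. 213, Birkh\"auser, 2003.
\bibitem{SvH} Y. Shenfeld and R. van Handel, Mixed volumes and the Bochner method, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{Zhang} P. B. Zhang, Normalized skew Schur polynomials are Lorentzian, arXiv:2608.12266.
\end{thebibliography}

\end{document}
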